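\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\rlQ}{\mathsf{Q}}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}

\title{Finite generation of cohomology for KLR algebras in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

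\begin{document}
\maketitle

\begin{abstract}
We prove that every cyclotomic quiver Hecke algebra $R^\La(\beta)$ has finitely generated cohomology, in every symmetrisable type, level and characteristic. More precisely, we construct Hochschild classes of degrees $2,4,\dots,2\Ht(\beta)$ over which the Hochschild cohomology ring and all modules $\Ext^*(M,N)$ are finitely generated.
\end{abstract}

\section{Introduction}

\emph{KLR algebras}, or \emph{quiver Hecke algebras}, are the algebras $R(\beta)$ that Khovanov--Lauda \cite{KL} and Rouquier \cite{Ro} attached to a symmetrisable Cartan datum. Their \emph{cyclotomic quotients} $R^\La(\beta)$ are finite-dimensional symmetric algebras \cite{SVV} which categorify integrable highest weight modules \cite{KK}. In type $A$ they include the blocks of symmetric groups and of Ariki--Koike algebras \cite{BK}. One would therefore like to know how far the algebras $R^\La(\beta)$ behave like blocks of finite groups.

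Representation type gives some evidence. Erdmann and Nakano \cite{EN} determined it for Hecke algebras of type $A$, detecting wildness through the \emph{complexity} of modules, that is, the rate of growth of their minimal projective resolutions. For level one in affine type $C$, Ariki--Park \cite{AP} and Chung--Hudak \cite{CH} found a parallel answer in terms of the defect, and higher levels in affine types $A$ and $C$ are treated in \cite{ASW,AHSW}. Almost all blocks turn out to be wild. For finite groups, one can still study wild blocks by means of support varieties, which rest on the finite generation theorem of Evens and Venkov \cite{Ev,Ve}. By \cite{EHSST}, the same theory is available for a self-injective algebra $A$ that satisfies the following condition.
\begin{quote}
\textbf{(Fg)} The ring $\HH^*(A)$ is Noetherian, and $\Ext^*_A(M,N)$ is a finitely generated $\HH^*(A)$-module for all finite-dimensional $A$-modules $M$ and $N$.
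\end{quote}
This is a strong condition, which fails for most symmetric algebras with radical cube zero \cite{ES}.

In characteristic zero, Linckelmann \cite{Li} proved (Fg) for Hecke algebras of type $A$, and for types $B$ and $D$ under restrictions on the parameter. Related results in that setting are due to Benson--Erdmann--Mikaelian \cite{BEM} and Nakano--Xiang \cite{NX}. Tame Hecke algebras are treated in \cite{SS,ES}, and Benson \cite{Be} computed the Ext algebra of the nilCoxeter algebra. Linckelmann's proof reduces to a parabolic subalgebra that plays the role of a Sylow subgroup. No such subalgebra is known for a general $R^\La(\beta)$, and to our knowledge even the finiteness of complexity has been open.

In this paper we prove (Fg) for all $R^\La(\beta)$. Our model is Venkov's proof, which for the symmetric group uses the Chern classes of the reflection representation. For $\beta$ of height $n$ we construct a total class
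\[
c(\beta)=1+c_1(\beta)+\dots+c_{n-1}(\beta),\qquad c_k(\beta)\in\HH^{2k}(R(\beta)),
\]
that satisfies a Whitney sum formula with respect to parabolic induction.

First, we study the Coxeter complex of $R(\beta)$, an analogue of the complexes for Hecke algebras in \cite{Ka,LS}. It yields a twisted class of degree $n-1$, and we show that this class comes from local cohomology along a curve in the spectrum of the centre. Next, we show that these local classes commute with one another up to sign. This is the key step: it can be checked at the generic points of a product of two curves, where the intertwiners are invertible. Koszul duality then assembles the local classes into $c(\beta)$, and finite generation for $R(\beta)$ follows by induction over parabolic subalgebras. Finally, we pass to $R^\La(\beta)$ by adding one strand, as in Webster's work \cite{We}, and adapting an exact sequence of Kang and Kashiwara \cite{KK}. The main result is Theorem~\ref{main}.

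\section{Background}

\subsection{Lie theory notation}

Throughout, $\F$ is an algebraically closed field of any characteristic. Let $(a_{ij})_{i,j\in I}$ be a symmetrisable generalised Cartan matrix, with simple roots $\alpha_i$, simple coroots $\alpha_i^\vee$ and set of dominant integral weights $\mathsf P^+$. Put $\rlQ^+=\bigoplus_i\mathbb Z_{\ge0}\alpha_i$. For $\beta\in\rlQ^+$ of height $\Ht(\beta)=n$, let $I^\beta$ be the set of $\nu\in I^n$ with $\alpha_{\nu_1}+\dots+\alpha_{\nu_n}=\beta$. A \emph{composition} of $\beta$ is a sequence $\la=(\beta_1,\dots,\beta_r)$ of nonzero elements of $\rlQ^+$ with sum $\beta$. It is \emph{proper} if $r\ge2$.

\subsection{Quiver Hecke algebras}

Fix $Q_{ij}\in\F[u,v]$ with $Q_{ii}=0$ and $Q_{ij}(u,v)=Q_{ji}(v,u)$. Our only further assumption is that for $i\ne j$,
\begin{equation}\label{monic}
Q_{ij}(u,v)=t_{ij}u^{m_{ij}}+(\text{terms of lower degree in }u),\qquad t_{ij}\in\F^\times,\ m_{ij}\ge0.
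\end{equation}
All the usual choices satisfy this with $m_{ij}=-a_{ij}$. We make no use of the grading.

\begin{defn}
The \emph{quiver Hecke algebra} $R(\beta)$ is generated by the commutative algebra $P_\beta=\bigoplus_{\nu\in I^\beta}\F[x_1,\dots,x_n]e(\nu)$, in which the $e(\nu)$ are orthogonal idempotents, and by $\psi_1,\dots,\psi_{n-1}$. The relations are $\psi_ke(\nu)=e(s_k\nu)\psi_k$, $\psi_k\psi_l=\psi_l\psi_k$ for $|k-l|>1$, and
\begin{align*}
(\psi_kx_l-x_{s_k(l)}\psi_k)e(\nu)&=\delta_{\nu_k,\nu_{k+1}}(\delta_{l,k+1}-\delta_{l,k})e(\nu),\\
\psi_k^2e(\nu)&=Q_{\nu_k,\nu_{k+1}}(x_k,x_{k+1})e(\nu),\\
(\psi_{k+1}\psi_k\psi_{k+1}-\psi_k\psi_{k+1}\psi_k)e(\nu)&=\delta_{\nu_k,\nu_{k+2}}
\frac{Q_{\nu_k,\nu_{k+1}}(x_k,x_{k+1})-Q_{\nu_k,\nu_{k+1}}(x_{k+2},x_{k+1})}{x_k-x_{k+2}}e(\nu).
\end{align*}
For $\La\in\mathsf P^+$, the algebra $R^\La(\beta)$ is the quotient by the relations $x_1^{\langle\alpha_{\nu_1}^\vee,\La\rangle}e(\nu)=0$.
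\end{defn}

The polynomial ring $Z_\beta=P_\beta^{\Sym_n}$ is central in $R(\beta)$. When $\beta$ is understood we write $R$, $P$ and $Z$. Choosing reduced expressions gives elements $\psi_w$ for $w\in\Sym_n$, well defined modulo shorter terms. They form a basis of $R$ as a left or right $P$-module \cite[Thm.~3.7]{Ro}, so $R$ is free of finite rank over $Z$.

For a composition $\la$, concatenation embeds $R_\la=R(\beta_1)\otimes\dots\otimes R(\beta_r)$ in $R$. We denote its identity by $e(\la)$ and put $Z_\la=\bigotimes_jZ_{\beta_j}$. The modules $Re(\la)$ and $e(\la)R$ are free over $R_\la$, with bases given by the $\psi_w$ for minimal length coset representatives $w$.

The \emph{intertwiners} $\Phi_k\in R$ are defined by $\Phi_ke(\nu)=((x_{k+1}-x_k)\psi_k-1)e(\nu)$ if $\nu_k=\nu_{k+1}$, and $\Phi_ke(\nu)=\psi_ke(\nu)$ otherwise. The next lemma follows from the polynomial representation \cite[Prop.~3.12]{Ro}, which does not require the $Q_{ij}$ to be homogeneous.

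\begin{lem}[{\cite[Lem.~1.3.1]{KKK}}]\label{inter}
The $\Phi_k$ satisfy the braid relations, and so define elements $\Phi_w$. We have $\Phi_wf=w(f)\Phi_w$ for $f\in P$, and $\Phi_w\psi_k=\psi_{w(k)}\Phi_w$ if $w(k+1)=w(k)+1$. Moreover $\Delta_w:=\Phi_{w^{-1}}\Phi_w$ is given by
\[
\Delta_we(\nu)=\prod_{p<q,\ w(p)>w(q),\ \nu_p\ne\nu_q}Q_{\nu_p,\nu_q}(x_p,x_q)\,e(\nu).
\]
\end{lem}

\subsection{Ordered set partitions}\label{generic}

Fix $\mathbf i=(i_1,\dots,i_n)\in I^\beta$ and let $U=\F[u_1,\dots,u_n]$ be a copy of the $Z$-algebra $Pe(\mathbf i)$. It is a free $Z$-module having $Z$ as a direct summand. Let $L$ be its field of fractions, and write $X_L=X\otimes_ZL$. For $a\ne b$ set
\[
d_{ab}=Q_{i_a,i_b}(u_a,u_b)\ \text{ if }i_a\ne i_b,\qquad d_{ab}=u_a-u_b\ \text{ if }i_a=i_b.
\]

Each $o\in\Sym_n$ gives a $Z$-algebra map $P\to U$ with $x_p\mapsto u_{o(p)}$ and $e(i_{o(1)},\dots,i_{o(n)})\mapsto1$. These maps are distinct and $P$ has rank $n!$ over $Z$, so $P_L=\bigoplus_oL\eps_o$ for orthogonal idempotents $\eps_o$. The $\Phi_w$ are invertible in $R_L$, form a basis over $P_L$, and satisfy $\Phi_w\eps_o=\eps_{ow^{-1}}\Phi_w$. Hence $R_L$ is a full matrix algebra with diagonal matrix units $\eps_o$.

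Let $\bS=(S_1,\dots,S_r)$ be an ordered set partition of $\{1,\dots,n\}$. Its \emph{weight} is the composition with parts $\sum_{a\in S_j}\alpha_{i_a}$. We say that $o$ \emph{refines} $\bS$ if the list $o(1),\dots,o(n)$ runs first through $S_1$, then through $S_2$, and so on. Let $\eps_\bS$ be the sum of the corresponding $\eps_o$. Then $(R_\la)_L=\bigoplus\eps_\bS R_L\eps_\bS$, summed over the $\bS$ of weight $\la$, and therefore
\begin{equation}\label{split}
\big(Re(\la)\otimes_{R_\la}e(\la)R\big)_L=\bigoplus_{\bS\text{ of weight }\la}R_L[\bS].
\end{equation}
Here $R_L[\bS]$ stands for $R_L\eps_\bS\otimes_{\eps_\bS R_L\eps_\bS}\eps_\bS R_L$, which we identify with $R_L$ by multiplication. If $\bS'$ is obtained from $\bS$ by merging adjacent parts, then the natural map sends $y[\bS]$ to $y[\bS']$.

\begin{lem}\label{regular}
Let $U'\subset L$ be a localisation of $U$ in which $d_{ab}$ is invertible whenever $a$ and $b$ lie in different parts of $\bS$. Then $1[\bS]$ belongs to $(Re(\la)\otimes_{R_\la}e(\la)R)\otimes_ZU'$.
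\end{lem}

\begin{proof}
The space $\Spec(P\otimes_ZU')$ is the union of $n!$ sections over $\Spec U'$, indexed by $o$. The sections $o$ and $o'$ can meet only where $i_{o(p)}=i_{o'(p)}$ and $u_{o(p)}=u_{o'(p)}$ for all $p$. This forces $o(p)$ and $o'(p)$ to lie in the same part of $\bS$. Thus the union of the sections refining $\bS$ is open and closed, and $\eps_\bS\in P\otimes_ZU'$.

Let $w$ run over the permutations that are increasing on each block of positions of $\la$. By Lemma~\ref{inter}, $\Delta_w$ is a unit on each section refining $\bS$. So $\sum_w\Phi_w\eps_\bS\Delta_w^{-1}\otimes\eps_\bS\Phi_{w^{-1}}$ is defined over $U'$. It lies in $R_L[\bS]$, and multiplication sends it to $\sum_w\Phi_w\eps_\bS\Phi_w^{-1}=1$.
\end{proof}

\subsection{Bimodules and local cohomology}\label{bimod}

By a \emph{bimodule} over $R=R(\beta)$ we mean a module over $R\otimes_ZR^{\mathrm{op}}$. Let $\mathcal D_\beta$ be the derived category of bimodules. For any $Z$-algebra $E$, a morphism $c\colon R\to R[2k]$ in $\mathcal D_\beta$ acts on each object $M$ of the derived category of $R\otimes_ZE$ by $c\otimes^{\mathbf L}_RM\colon M\to M[2k]$. This action is natural and commutes with shifts. In particular the actions of any two such classes commute, and long exact sequences of Ext groups are linear for them.

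The \emph{convolution} of bimodules $X$ over $R(\beta)$ and $Y$ over $R(\gamma)$ is
\[
X\circ Y=R(\beta+\gamma)e(\beta,\gamma)\otimes_{R_{(\beta,\gamma)}}(X\otimes Y)\otimes_{R_{(\beta,\gamma)}}e(\beta,\gamma)R(\beta+\gamma).
\]
It is associative and exact in both variables. The ring $Z_\beta\otimes Z_\gamma$ acts on the middle factor by bimodule endomorphisms, and for this action $X\circ Y$ is a finite direct sum of copies of $X\otimes Y$. Multiplication gives associative maps $\mu\colon R(\beta)\circ R(\gamma)\to R(\beta+\gamma)$. We reserve $\circ$ for convolution and write composition by juxtaposition.

To a point of $\F^n$ attach the graph on $\{1,\dots,n\}$ in which $a$ and $b$ are joined when $d_{ab}$ vanishes there. The points whose graph has at most $n-k$ connected components form a closed set. Let $T^k_\beta\subset\Spec Z$ be its image. By \eqref{monic}, once one coordinate in a connected component is fixed, there are only finitely many possibilities for the others. Hence $T^k_\beta$ has codimension at least $k$.

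Since $R$ is free over the regular ring $Z$, its local cohomology along $T_\beta^k$ vanishes in degrees below $k$. So there is a canonical morphism in $\mathcal D_\beta$
\[
\iota\colon\Gamma^k_\beta[-k]\to R,\qquad\text{where }\Gamma^k_\beta=H^k_{T^k_\beta}(R).
\]
Note that $\Gamma^0_\beta=R$.

\begin{lem}\label{loc}
\begin{enumerate}
\item If a bimodule $N$ is supported on $T^k_\beta$, then composition with $\iota$ is a bijection $\Hom(N,\Gamma^k_\beta)\to\Hom_{\mathcal D_\beta}(N[-k],R)$.
\item An element of $\Gamma^k_\beta$ is zero if it vanishes after localising at each prime of $Z$ of height $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $T=T^k_\beta$. The cone of $\mathbf R\Gamma_T(R)\to R$ is a bounded complex of sums of localisations $R[f^{-1}]$, where $f$ vanishes on $T$. As $N[f^{-1}]=0$, no shift of $N$ has a nonzero morphism to this cone. Now (1) follows, because $\mathbf R\Gamma_T(R)$ has no cohomology below degree $k$. If $\mathfrak p\in T$ has height greater than $k$, then $H^0_{\mathfrak p}((\Gamma^k_\beta)_{\mathfrak p})=H^k_{\mathfrak p}(R_{\mathfrak p})=0$. So all associated primes of $\Gamma^k_\beta$ have height $k$, which gives (2).
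\end{proof}

The map $\Spec(Z_\beta\otimes Z_\gamma)\to\Spec Z_{\beta+\gamma}$ sends $T^k_\beta\times T^l_\gamma$ into $T^{k+l}_{\beta+\gamma}$. By Lemma~\ref{loc}(1), there is a unique bimodule map
\begin{equation}\label{defm}
m\colon\Gamma^k_\beta\circ\Gamma^l_\gamma\to\Gamma^{k+l}_{\beta+\gamma}\qquad\text{with}\qquad\iota m=\mu(\iota\circ\iota).
\end{equation}
Uniqueness shows that $m$ is associative.

\section{The Coxeter complex of $R(\beta)$}

Let $n=\Ht(\beta)\ge1$. The \emph{Coxeter complex} $C_\beta$ has in homological degree $r-1$ the bimodule
\[
\bigoplus_{\la=(\beta_1,\dots,\beta_r)}R(\beta_1)\circ\dots\circ R(\beta_r)=\bigoplus_{\la=(\beta_1,\dots,\beta_r)}Re(\la)\otimes_{R_\la}e(\la)R.
\]
Its differential is the alternating sum of the multiplications of adjacent factors. It has $R$ in degree $0$ and $R\otimes_PR$ in degree $n-1$. Let $K_\beta\subset R\otimes_PR$ be its homology in degree $n-1$.

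By \eqref{split} we have $(C_\beta)_L=R_L\otimes_\F\mathsf O$, where $\mathsf O$ is the complex whose basis consists of the ordered set partitions and whose differential merges adjacent parts. Regarding a permutation as an ordered partition into singletons, we get
\begin{equation}\label{Kgen}
(K_\beta)_L=R_L\cdot\sum_{o\in\Sym_n}\sgn(o)[o].
\end{equation}

\begin{prop}\label{cox}
The complex $C_\beta$ has homology only in degree $n-1$. The bimodule $K_\beta$ is free of rank one on each side, and $K_\beta\otimes_RK_\beta\cong R$.
\end{prop}

\begin{proof}
For $J\subset\{1,\dots,n-1\}$, let $R_J$ be generated by $P$ and the $\psi_j$ with $j\in J$. Then $C_\beta=\bigoplus_JR\otimes_{R_J}R$. The summand indexed by $J$ is a free left $R$-module on the elements $1\otimes\psi_w$ with $J\subset J(w):=\{j\mid s_jw>w\}$. Filter by the length of $w$. In the associated graded complex, the map from $J$ to $J\cup\{j\}$ sends $1\otimes\psi_w$ to $\pm1\otimes\psi_w$ if $j\in J(w)$, and to zero otherwise. So the associated graded complex is the sum over $w$ of the augmented cochain complexes of the simplices $J(w)$, with coefficients in $R$. These are exact unless $w$ is the longest element $w_0$. This proves the first claim. It also shows that taking the coefficient of $1\otimes\psi_{w_0}$ is an isomorphism $K_\beta\to R$ of left modules.

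Define $\varphi_k\in R_L$ by $\varphi_ke(\nu)=(\psi_k-\delta_{\nu_k,\nu_{k+1}}(x_{k+1}-x_k)^{-1})e(\nu)$. This differs from $\Phi_k$ by a factor that depends only on the two strands being crossed. Hence the $\varphi_k$ satisfy the braid relations, and $\varphi_wf=w(f)\varphi_w$ for $f\in P_L$. Put
\[
\kappa=\sum_{w\in\Sym_n}\sgn(w)\,\varphi_w\otimes\varphi_{w^{-1}w_0}\in(R\otimes_PR)_L.
\]
The terms indexed by $w$ and $ws_k$ cancel in $(R\otimes_{R_{\{k\}}}R)_L$, so $\kappa\in(K_\beta)_L$. The coefficient of $1\otimes\psi_{w_0}$ in $\kappa$ is $1$. Therefore $\kappa$ lies in $K_\beta$ and freely generates it on the left, and the rule $\kappa y=\sigma(y)\kappa$ defines an algebra endomorphism $\sigma$ of $R$.

Clearly $\sigma(f)=w_0(f)$ for $f\in P$. If $s_kw>w$, then the terms of $\kappa$ indexed by $w$ and $s_kw$ add up to $\pm(y\varphi_{n-k}-\varphi_ky)$, where $y=\varphi_w\otimes\varphi_{w^{-1}s_kw_0}$. On $e(\nu)$, the element $\varphi_k^2$ equals $Q_{\nu_k,\nu_{k+1}}(x_k,x_{k+1})$ or $-(x_k-x_{k+1})^{-2}$, so $\varphi_k^2y=y\varphi_{n-k}^2$. It follows that $\varphi_k\kappa=-\kappa\varphi_{n-k}$, and hence $\sigma(\psi_{n-k})=-\psi_k$. Thus $\sigma^2=1$, which proves the remaining claims.
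\end{proof}

Let $\mathcal I_\beta\subset\mathcal D_\beta$ be the triangulated subcategory generated by the bimodules $Re(\la)\otimes_{R_\la}Y$, where $\la$ is proper and $Y$ is an $R_\la\otimes_ZR^{\mathrm{op}}$-module that is finitely generated and projective as a right $R$-module. It is stable under $-\otimes_RK_\beta$.

\begin{prop}\label{lift}
If $n\ge2$, there is a bimodule map $\omega_\beta\colon K_\beta\to\Gamma^{n-1}_\beta$ such that the cone of $\iota\omega_\beta\colon K_\beta\to R[n-1]$ lies in $\mathcal I_\beta$.
\end{prop}

\begin{proof}
Let $\zeta\colon R\to C_\beta$ be the inclusion of the term of degree zero. Its cone lies in $\mathcal I_\beta$. By Proposition~\ref{cox}, tensoring with $K_\beta$ gives a morphism $\zeta'\colon K_\beta\to R[n-1]$ whose cone lies in $\mathcal I_\beta$. We show that $\zeta'$ factors through $\iota$.

Let $\mathcal S$ be the set of proper subsets of $\{1,\dots,n\}$ containing $1$. For $S\in\mathcal S$ put $D_S=\prod_{a\in S,\,b\notin S}d_{ab}$. The $D_S$ all vanish exactly at the points whose graph is connected. Consider the stable Koszul complex
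\[
\check U=\bigotimes_{S\in\mathcal S}\big(U\to U[D_S^{-1}]\big),
\]
with tensor products over $U$. For each $\mathcal J\subset\mathcal S$ it has a term $U_{\mathcal J}=U[D_S^{-1}\mid S\in\mathcal J]$ in cohomological degree $|\mathcal J|$. Its cohomology is supported on $T^{n-1}_\beta$ and vanishes in degrees below $n-1$.

Let $\mathsf O_{\mathcal J}\subset\mathsf O$ be the subcomplex spanned by those $\bS$ for which $1\in S_1$ and all parts lie in the Boolean algebra generated by $\mathcal J$. Suppose that $\mathcal J\neq\varnothing$, and send $\bS$ to the chain $S_1\subset S_1\cup S_2\subset\cdots$ of its proper initial unions. Up to a shift, this identifies $\mathsf O_{\mathcal J}$ with the augmented chain complex of a poset with least element $\bigcap_{S\in\mathcal J}S$. So $\mathsf O_{\mathcal J}$ is exact.

We now choose $\xi_{\mathcal J}\in\mathsf O_{\mathcal J}$ of homological degree $|\mathcal J|$ so that $\xi=(\xi_{\mathcal J})$ is a cycle of total degree zero in $\mathsf O\otimes_\F\check U$. Take $\xi_\varnothing$ to be the partition with one part. For $\mathcal J\ne\varnothing$, the condition is that the boundary of $\xi_{\mathcal J}$ is the signed sum of the $\xi_{\mathcal J\setminus\{S\}}$ prescribed by the differential of $\check U$. By induction on $|\mathcal J|$, this sum is a cycle in $\mathsf O_{\mathcal J}$, so $\xi_{\mathcal J}$ exists.

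By Lemma~\ref{regular}, the element $1\otimes\xi_{\mathcal J}$ of $(C_\beta)_L$ lies in $C_\beta\otimes_ZU_{\mathcal J}$, and it commutes with $R$. Hence $y\mapsto y\otimes\xi$ is a map of complexes of bimodules $R\to C_\beta\otimes_Z\check U$. Composing it with the projection $\check U\to U$ and a $Z$-linear retraction $U\to Z$ gives $\zeta$.

It follows that $\zeta'$ factors through $R\otimes_Z\check U[n-1]$. This complex has no cohomology in negative degrees. So $\zeta'$ factors through its cohomology in degree zero, which is a bimodule supported on $T^{n-1}_\beta$. Now apply Lemma~\ref{loc}(1).
\end{proof}

We fix such a map $\omega_\beta$ for each $\beta$. For $n=1$ we have $K_\beta=R=\Gamma^0_\beta$, and we let $\omega_\beta$ be the identity.

\section{Chern classes of $R(\beta)$}

By exactness of convolution, $K_\beta\circ K_\gamma$ is the part of $Re(\beta,\gamma)\otimes_Pe(\beta,\gamma)R$ killed by all multiplications of adjacent factors other than the one at position $\Ht(\beta)$. Here $R=R(\beta+\gamma)$. So inserting $e(\beta,\gamma)$ in the middle defines coassociative maps
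\[
\delta_{\beta,\gamma}\colon K_{\beta+\gamma}\to K_\beta\circ K_\gamma.
\]

\begin{lem}\label{commute}
Let $\beta$ and $\gamma$ have heights $a,b\ge1$, and put
\[
\omega_\beta*\omega_\gamma=m(\omega_\beta\circ\omega_\gamma)\delta_{\beta,\gamma}\colon K_{\beta+\gamma}\to\Gamma^{a+b-2}_{\beta+\gamma}.
\]
Then $(-1)^a\omega_\beta*\omega_\gamma+(-1)^b\omega_\gamma*\omega_\beta=0$ and $\omega_\beta*\omega_\beta=0$.
\end{lem}

\begin{proof}
Let $w(p)=p+b$ for $p\le a$ and $w(p)=p-a$ for $p>a$. Put $\Delta=\Delta_we(\beta,\gamma)\in Z_\beta\otimes Z_\gamma$. By Lemma~\ref{inter}, there is a natural bimodule map
\[
\tau\colon X\circ Y\to Y\circ X,\qquad r\otimes(x\otimes y)\otimes r'\mapsto r\Phi_{w^{-1}}\otimes(y\otimes x)\otimes\Phi_wr'.
\]
It satisfies $\tau\theta=\theta'\tau$, where $\theta\mapsto\theta'$ is the flip $Z_\beta\otimes Z_\gamma\to Z_\gamma\otimes Z_\beta$. For $X=R(\beta)$ and $Y=R(\gamma)$ we have $\mu\tau=\mu\Delta$. The map $\tau$ extends to complexes with the Koszul sign, so \eqref{defm} and Lemma~\ref{loc}(1) give
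\begin{equation}\label{sign1}
m\tau=(-1)^{(a-1)(b-1)}m\Delta\qquad\text{on }N:=\Gamma^{a-1}_\beta\circ\Gamma^{b-1}_\gamma.
\end{equation}
Next take $X=R(\beta)\otimes_{P_\beta}R(\beta)$ and $Y=R(\gamma)\otimes_{P_\gamma}R(\gamma)$. Over $L$, the map $\tau\Delta^{-1}$ sends $y[o]$ to $y[ow^{-1}]$. Since $\sgn(w)=(-1)^{ab}$ and $K_\gamma\circ K_\beta$ is torsion-free over $Z_{\beta+\gamma}$, it follows from \eqref{Kgen} that
\begin{equation}\label{sign2}
\tau\delta_{\beta,\gamma}=(-1)^{ab}\Delta'\delta_{\gamma,\beta}.
\end{equation}

By Lemma~\ref{loc}(2), it suffices to prove the two identities after localising at a prime $\mathfrak p$ of $Z_{\beta+\gamma}$ of height $a+b-2$. The sets $T^{a-1}_\beta$ and $T^{b-1}_\gamma$ have dimension at most one. So the support of $N_{\mathfrak p}$ over $(Z_\beta\otimes Z_\gamma)_{\mathfrak p}$ consists of generic points of products $V\times V'$, where $V\subset T^{a-1}_\beta$ and $V'\subset T^{b-1}_\gamma$ are irreducible curves.

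We claim that $\Delta$ does not vanish identically on $V\times V'$. Fix a closed point of $V$. By \eqref{monic}, the vanishing of $\Delta$ forces some coordinate of the point of $V'$ to lie in a fixed finite set. The graph of that point is connected, so this happens for only finitely many points of $V'$. This proves the claim, and hence $\Delta$ acts invertibly on $N_{\mathfrak p}$.

Write $\rho=(\omega_\beta\circ\omega_\gamma)\delta_{\beta,\gamma}$ and $\rho'=(\omega_\gamma\circ\omega_\beta)\delta_{\gamma,\beta}$. By \eqref{sign2} and naturality, $\tau\Delta^{-1}\rho=(-1)^{ab}\rho'$ at $\mathfrak p$. Let $\theta$ be any fraction in $Z_\beta\otimes Z_\gamma$ whose denominator acts invertibly on $N_{\mathfrak p}$. Then \eqref{sign1} gives
\begin{equation}\label{sign3}
m\theta\rho=(-1)^{(a-1)(b-1)}m\tau\Delta^{-1}\theta\rho=(-1)^{a+b+1}m\theta'\rho'.
\end{equation}
The case $\theta=1$ is the first identity.

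For the second, let $\gamma=\beta$, so that $\rho'=\rho$. By Noether normalisation, there is $f\in Z_\beta$ that is nonconstant on every curve in $T^{a-1}_\beta$. Then we may take $\theta=(f\otimes1)/(f\otimes1-1\otimes f)$. As $\theta+\theta'=1$, equation \eqref{sign3} gives $m\rho=m\theta\rho+m\theta'\rho=0$. This argument is valid in characteristic two as well.
\end{proof}

Let $W=\bigoplus_\beta W_\beta$ be the free algebra under convolution on the $K_\gamma$ for $\gamma\ne0$, with $K_\gamma$ in homological degree $\Ht(\gamma)-1$. Thus $W_\beta$ has $\bigoplus K_{\beta_1}\circ\dots\circ K_{\beta_r}$ in degree $n-r$. We give $W$ the graded derivation determined by
\[
d|_{K_\gamma}=\sum_{\gamma'+\gamma''=\gamma,\ \gamma',\gamma''\ne0}(-1)^{\Ht(\gamma')}\delta_{\gamma',\gamma''}.
\]

\begin{lem}\label{cobar}
We have $d^2=0$. The multiplication $R\otimes_PR\to R$ in degree zero gives quasi-isomorphisms $W_\beta\to R(\beta)$, which carry the product of $W$ to $\mu$.
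\end{lem}

\begin{proof}
This is the usual argument for Koszul algebras \cite{Pr}. The bar construction $\mathsf B$ of the algebra $(\bigoplus_\gamma R(\gamma),\mu)$ has component $C_\gamma[1]$ in each weight $\gamma\ne0$. The $K_\gamma$, placed in degrees $\Ht(\gamma)$, together with $\F$ in weight zero, form a subcoalgebra $\mathsf K$. By definition $W$ is its cobar construction $\Omega\mathsf K$, so $d^2=0$.

By Proposition~\ref{cox}, the inclusion $\mathsf K\to\mathsf B$ is a quasi-isomorphism. Filtering by the number of cobar factors and using exactness of convolution, we see that $\Omega\mathsf K\to\Omega\mathsf B$ is one too. Finally, filter $\Omega\mathsf B$ by the total number of factors $R(\gamma)$. The graded piece belonging to a composition with $r$ parts is $R(\beta_1)\circ\dots\circ R(\beta_r)$ tensored with $r-1$ copies of the exact complex $\F\xrightarrow{\sim}\F$. Only $r=1$ contributes to homology, so the algebra map $\Omega\mathsf B\to\bigoplus_\gamma R(\gamma)$ is a quasi-isomorphism. All these filtrations are finite in each weight.
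\end{proof}

\begin{thm}\label{chern}
For each $\beta$ of height $n\ge1$ there are morphisms $c_k(\beta)\colon R\to R[2k]$ in $\mathcal D_\beta$, for $0\le k\le n-1$, with $c_0(\beta)=1$ and the following properties. Write $c(\beta)=\sum_kc_k(\beta)$.
\begin{enumerate}
\item For every composition $\la=(\beta_1,\dots,\beta_r)$ of $\beta$, we have
\[
c(\beta)\otimes_RRe(\la)=Re(\la)\otimes_{R_\la}\big(c(\beta_1)\otimes\dots\otimes c(\beta_r)\big)
\]
in the derived category of $R\otimes_ZR_\la^{\mathrm{op}}$-modules.
\item If $n\ge2$, the cone of $c_{n-1}(\beta)$ lies in $\mathcal I_\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
As $W$ is free and $m$ is associative, the $\omega_\gamma$ extend to an algebra map $F\colon W\to\bigoplus_{\beta,k}\Gamma^k_\beta$. It sends the part of $W_\beta$ of degree $k$ to $\Gamma^k_\beta$. On $K_\gamma$ we have
\[
Fd=\sum_{\gamma'+\gamma''=\gamma}(-1)^{\Ht(\gamma')}\,\omega_{\gamma'}*\omega_{\gamma''}=0
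\]
by Lemma~\ref{commute}. Since $d$ is a derivation, $Fd=0$ on all of $W$. So the components of $F$ are chain maps $F_k\colon W_\beta\to\Gamma^k_\beta[k]$. Using Lemma~\ref{cobar}, define
\[
c_k(\beta)\colon\ R\cong W_\beta\xrightarrow{\ F_k\ }\Gamma^k_\beta[k]\xrightarrow{\ \iota[2k]\ }R[2k].
\]
The map $F_0$ is the quasi-isomorphism of Lemma~\ref{cobar}, so $c_0(\beta)=1$.

The multiplicativity of $F$ and \eqref{defm} give $c(\beta)\mu=\mu\,(c(\beta_1)\circ\dots\circ c(\beta_r))$ on $Re(\la)\otimes_{R_\la}e(\la)R$. No signs occur, because the shifts $[2k]$ are even. Multiply by $e(\la)$ on the right, and precompose with the map $y\mapsto y\otimes e(\la)$ from $Re(\la)$. This map is the unit of an adjunction between exact functors, so it is natural in the derived category. Its composite with $\mu$ is the identity, and (1) follows.

The class $c_{n-1}(\beta)$ is the projection $W_\beta\to K_\beta[n-1]$ followed by a shift of $\iota\omega_\beta$. The kernel of the projection has terms $K_{\beta_1}\circ\dots\circ K_{\beta_r}$ with $r\ge2$, and these lie in $\mathcal I_\beta$ by Proposition~\ref{cox}. So (2) follows from Proposition~\ref{lift} and the octahedral axiom.
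\end{proof}

\section{Cohomology of $R(\beta)$}\label{affine}

We treat $R(\beta)$ together with a quotient that is needed in the next section. Let $z\in Z_\beta$ be either $0$, or the element $\sum_\nu\sum_{p:\,\nu_p=i}x_pe(\nu)$ for some vertex $i$ that occurs exactly once in $\beta$. For a composition $\la=(\beta_1,\dots,\beta_r)$ of $\beta$, put $\bar R_\la=R_\la/zR_\la$. Let $H_\la$ be the graded polynomial ring over $Z_\la$ on the symbols $c_k(\beta_j)$, for $1\le j\le r$ and $1\le k<\Ht(\beta_j)$. By Section~\ref{bimod}, $H_\la$ acts on Ext groups over $\bar R_\la$.

\begin{thm}\label{fgaff}
For all finitely generated $\bar R_\la$-modules $M$ and $N$, the $H_\la$-module $\Ext^*_{\bar R_\la}(M,N)$ is finitely generated. In particular, $\Ext^*_{R(\beta)}(M,N)$ is finitely generated over $Z_\beta[c_1(\beta),\dots,c_{n-1}(\beta)]$ for all finitely generated $R(\beta)$-modules $M$ and $N$.
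\end{thm}

\begin{proof}
We use descending induction on $r$. If $r=n$, then $\bar R_\la$ is a polynomial ring and a quotient of $Z_\la$, and the claim follows from Hilbert's syzygy theorem. So assume that $r<n$.

Let $\la'$ be obtained from $\la$ by replacing one part $\beta_j$ with a proper composition $(\gamma_1,\dots,\gamma_s)$ of it. Let $X$ be a finitely generated $\bar R_{\la'}$-module. Induction is exact, so
\[
\Ext^*_{\bar R_\la}(\Ind X,N)\cong\Ext^*_{\bar R_{\la'}}(X,e(\la')N).
\]
The right side is finitely generated over $H_{\la'}$ by the inductive hypothesis. By Theorem~\ref{chern}(1), $H_\la$ acts on it through the map $H_\la\to H_{\la'}$ that extends $Z_\la\subset Z_{\la'}$, sends $c(\beta_j)$ to $c(\gamma_1)\cdots c(\gamma_s)$, and fixes the other classes.

This ring map is finite. Indeed, $Z_{\la'}$ is finite over $Z_\la$. Also, if polynomials in one variable over $\F$ have constant term $1$ and product $1$, then they all equal $1$. So the homogeneous components of $c(\gamma_1)\cdots c(\gamma_s)-1$ generate an ideal of finite codimension in the polynomial ring on the $c_k(\gamma_l)$. It follows that $\Ext^*_{\bar R_\la}(\Ind X,N)$ is finitely generated over $H_\la$.

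Now choose $j$ with $h=\Ht(\beta_j)\ge2$ and put $\eta=c_{h-1}(\beta_j)$. Complete its action on $M$ to a triangle
\[
M\xrightarrow{\ \eta\ }M[2h-2]\to M'\to M[1].
\]
Tensoring a generator of $\mathcal I_{\beta_j}$ with $M$ gives a module $\Ind X$ as above, with $X=Y\otimes_{R(\beta_j)}M$. By Theorem~\ref{chern}(2), $M'$ lies in the triangulated subcategory generated by such modules. As $H_\la$ is Noetherian, $\Ext^*(M',N)$ is finitely generated over it.

Put $E=\Ext^*_{\bar R_\la}(M,N)$. The triangle embeds $E/\eta E$ in a shift of $\Ext^*(M',N)$, so $E/\eta E$ is finitely generated. Since $E$ is non-negatively graded and $\eta$ has positive degree, lifts of homogeneous generators of $E/\eta E$ generate $E$.
\end{proof}

\section{Cohomology of $R^\La(\beta)$}

We now realise $R^\La(\beta)$ as a quotient of one of the algebras in Theorem~\ref{fgaff}, in such a way that Ext groups do not change. The main theorem and its consequences then follow.

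Fix $\La\in\mathsf P^+$. Add a vertex $\infty$ to $I$ and set
\[
Q_{i,\infty}(u,v)=Q_{\infty,i}(v,u)=(u-v)^{\langle\alpha_i^\vee,\La\rangle}\qquad(i\in I).
\]
Condition \eqref{monic} still holds, and it is all that the previous sections used. For $\beta\in\rlQ^+$, let $z\in Z_{\alpha_\infty+\beta}$ be the element attached to the vertex $\infty$ in Section~\ref{affine}. Put
\[
B_\beta=R(\alpha_\infty+\beta)/(z),\qquad e'=1-e(\alpha_\infty,\beta).
\]
Setting $e'=0$ in $B_\beta$ forces $\psi_1=0$ and $x_1=0$. The relation for $\psi_1^2$ then becomes the cyclotomic relation on the second strand, and the other relations become those of $R(\beta)$. Hence $B_\beta/B_\beta e'B_\beta\cong R^\La(\beta)$.

The exact sequence in the next proof is a version of \cite[Thm.~4.7]{KK}.

\begin{lem}\label{epi}
Let $A=R^\La(\beta)$. Then $A\otimes^{\mathbf L}_{B_\beta}A\cong A$, and $\Ext^*_A(M,N)\to\Ext^*_{B_\beta}(M,N)$ is an isomorphism for all $A$-modules $M$ and $N$.
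\end{lem}

\begin{proof}
It suffices to show that $\Ext^j_{B_\beta}(A,N)=0$ for all $j>0$ and all $A$-modules $N$. A projective resolution over $A$ then computes Ext over $B_\beta$, and the case $N=\Hom_\F(A,\F)$ gives the first claim. We use induction on $n=\Ht(\beta)$. For $n=0$ both algebras are $\F$.

Let $i$ occur in $\beta$, and put $\gamma=\alpha_\infty+\beta-\alpha_i$. Let $X=R(\alpha_i)=\F[x]$, and regard $Y=R^\La(\beta-\alpha_i)$ as a left $R(\gamma)$-module. We claim that there is an exact sequence of $B_\beta$-modules
\begin{equation}\label{ses}
0\to\Ind(X\otimes Y)\xrightarrow{\ g\ }\Ind(Y\otimes X)\to Ae(\beta-\alpha_i,\alpha_i)\to0.
\end{equation}

We have $\Ind(Y\otimes X)=\bigoplus_{p=1}^{n+1}\psi_p\cdots\psi_n(Y\otimes X)$, and $e'$ is the projection onto the summand $p=1$. Moving a generator of $R(\alpha_i)\otimes R(\gamma)$ past $\psi_1\cdots\psi_n$ produces error terms with fewer than $n$ crossings, and $e'$ kills these. Hence $f\otimes y\mapsto\psi_1\cdots\psi_n(y\otimes f)$ extends to a homomorphism $g$. Its image is the submodule generated by $e'\Ind(Y\otimes X)$. So its cokernel is $A\otimes_{B_\beta}\Ind(Y\otimes X)=Ae(\beta-\alpha_i,\alpha_i)$.

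By Lemma~\ref{inter}, $y\otimes f\mapsto\Phi_n\cdots\Phi_1(f\otimes y)$ extends to a homomorphism $g'$ in the opposite direction. The ring $Z_\gamma\otimes Z_{\alpha_i}$ acts on both induced modules, and this action commutes with $g$ and $g'$. Discarding terms with fewer than $n$ crossings as before, we get
\[
\Phi_1\cdots\Phi_n(y\otimes f)=\psi_1\cdots\psi_n\,\theta(y\otimes f),\qquad
\theta=\sum_{\nu\in I^\gamma}\ \prod_{p:\,\nu_p=i}(x_p-x)\,e(\nu).
\]
Here the $x_p$ act on $Y$, and the words $\nu$ include the letter $\infty$. By Lemma~\ref{inter}, $\theta g'g=g'g\theta$ is therefore multiplication by $\sum_\nu\prod_{p:\,\nu_p\ne i}Q_{i,\nu_p}(x,x_p)e(\nu)$. By \eqref{monic}, this is a polynomial in $x$ with invertible leading coefficient. It is injective on $X\otimes Y$, and hence on $\Ind(X\otimes Y)$. So $g$ is injective, which proves \eqref{ses}.

Since $e(\alpha_i,\gamma)N=0$, adjunction gives $\Ext^*_{B_\beta}(\Ind(X\otimes Y),N)=0$. From \eqref{ses} and adjunction we obtain
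\[
\Ext^j_{B_\beta}\big(Ae(\beta-\alpha_i,\alpha_i),N\big)\cong\Ext^j_{B_\beta}\big(\Ind(Y\otimes X),N\big)\cong\Ext^j_{B_{\beta-\alpha_i}}\big(Y,e(\gamma,\alpha_i)N\big).
\]
The last group vanishes for $j>0$ by induction, because $e(\gamma,\alpha_i)N$ is an $R^\La(\beta-\alpha_i)$-module. Summing over $i$ completes the proof.
\end{proof}

\begin{thm}\label{main}
Let $A=R^\La(\beta)$ be a cyclotomic quiver Hecke algebra of any symmetrisable type, and let $n=\Ht(\beta)$. There are classes $c_k\in\HH^{2k}(A)$, for $1\le k\le n$, such that
\begin{enumerate}
\item $\Ext^*_A(M,N)$ is a finitely generated $\F[c_1,\dots,c_n]$-module for all finite-dimensional $A$-modules $M$ and $N$; and
\item $\HH^*(A)$ is a finitely generated $\F[c_1,\dots,c_n]$-module.
\end{enumerate}
In particular, $A$ satisfies \textup{(Fg)}.
\end{thm}

\begin{proof}
Write $B=B_\beta$. The algebra $R(\alpha_\infty+\beta)$ is free over $\F[z]$, so applying $-\otimes^{\mathbf L}_{\F[z]}\F$ to $c_k(\alpha_\infty+\beta)$ gives a class $\bar c_k\in\HH^{2k}(B)$. Its action on $B$-modules is the one used in Theorem~\ref{fgaff}. By Lemma~\ref{epi},
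\[
c_k=A\otimes^{\mathbf L}_B\bar c_k\otimes^{\mathbf L}_BA
\]
is a class in $\HH^{2k}(A)$. It acts on $M\cong A\otimes^{\mathbf L}_BM$ by $A\otimes^{\mathbf L}_B(\bar c_k\otimes^{\mathbf L}_BM)$. By adjunction, the isomorphism $\Ext^*_A(M,N)\cong\Ext^*_B(M,N)$ therefore matches the actions of $c_k$ and $\bar c_k$.

By Theorem~\ref{fgaff}, this module is finitely generated over $Z_{\alpha_\infty+\beta}[c_1,\dots,c_n]$. The ring $Z_{\alpha_\infty+\beta}$ acts through its finite-dimensional image in $A$, which proves (1).

As $\F$ is algebraically closed, every simple $A\otimes_\F A^{\mathrm{op}}$-module has the form $\Hom_\F(M,N)$, and $\HH^*(A,\Hom_\F(M,N))\cong\Ext^*_A(M,N)$ as $\HH^*(A)$-modules. So (2) follows from (1) by induction along a composition series of $A$ over $A\otimes_\F A^{\mathrm{op}}$.
\end{proof}

The \emph{support variety} of an $A$-module $M$ is the support of $\Ext^*_A(M,M)$ over $\HH^{\mathrm{ev}}(A)$. Its \emph{complexity} is the least integer $s\ge0$ such that the $j$th term of a minimal projective resolution of $M$ has dimension $O(j^{s-1})$.

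\begin{cor}\label{cons}
Let $M$ and $N$ be finite-dimensional modules over $A=R^\La(\beta)$, and let $n=\Ht(\beta)$.
\begin{enumerate}
\item The series $\prod_{k=1}^n(1-t^{2k})\cdot\sum_j\dim\Ext^j_A(M,N)\,t^j$ is a polynomial. In particular, $M$ has complexity at most $n$.
\item If $M\neq0$, the complexity of $M$ is the dimension of its support variety. If $M$ is indecomposable of complexity one, then it is periodic.
\item The tree class of every component of the stable Auslander--Reiten quiver of $A$ is a finite Dynkin diagram, a Euclidean diagram, $A_\infty$, $D_\infty$ or $A^\infty_\infty$.
\item If some $A$-module has complexity at least three, then $A$ is wild.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem~\ref{main} and the Hilbert--Serre theorem. The algebra $A$ is symmetric by \cite{SVV}. Statements (2) and (3) hold for every symmetric algebra satisfying (Fg) by \cite{EHSST}, and (4) holds for every such algebra by \cite{BS}; see also \cite{FW}.
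\end{proof}

\begin{cor}
Every Ariki--Koike algebra over $\F$ with $q\ne0,1$ and nonzero cyclotomic parameters satisfies \textup{(Fg)}, in every level and characteristic.
\end{cor}

\begin{proof}
By \cite{DM}, such an algebra is Morita equivalent to a direct sum of tensor products of Ariki--Koike algebras whose parameters each lie in one $q$-orbit. By \cite{BK}, the latter are direct sums of algebras $R^\La(\beta)$. Condition (Fg) is preserved by Morita equivalence, by finite direct sums and, by the K\"unneth formula, by tensor products.
\end{proof}

\begin{rem}
Corollary~\ref{cons} applies in particular to all the wild blocks found in \cite{AP,CH,ASW,AHSW}. The bound $\Ht(\beta)$ on complexity is usually not sharp, and we have not determined the exact maximum. For example, the defect one blocks of \cite{CH} are Brauer tree algebras, so their modules have complexity at most one. It is natural to ask whether complexity is always bounded by the defect $(\La,\beta)-\frac12(\beta,\beta)$.
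\end{rem}

\end{document}
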